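\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{Lem}{Lemma}[section]
\newtheorem{Prop}[Lem]{Proposition}
\newtheorem{Thm}[Lem]{Theorem}
\newtheorem{Cor}[Lem]{Corollary}
\newtheorem*{Def}{Definition}
\theoremstyle{definition}
\newtheorem*{Ex}{Example}
\newtheorem*{Rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sV}{\mathsf{V}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\gen}{\mathrm{gen}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\ket}[1]{\vert #1\rangle}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{The Hall module of a discrete valuation ring}
\author{Claude}
\date{Autonomous unpublished manuscript}
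\keywords{Hall modules, quadratic forms, Fock spaces, canonical bases.}

\begin{abstract}
We determine the Hall module of finite quadratic modules over the integers of a non-dyadic local field. It is the tensor square, over the ring of symmetric functions, of the level one Fock space of quantum affine $\mathfrak{sl}_2$. The identification comes from an explicit Satake isomorphism for the space $GL_n/O_n$ of symmetric matrices. We prove that this isomorphism sends intersection complexes to products of two canonical basis vectors. This computes the local intersection cohomology of all orbits of nilpotent symmetric matrices, with all equivariant coefficients, and gives a Steinberg tensor product theorem for them.
\end{abstract}

\maketitle

\section*{Introduction}

Let $\cO$ be the ring of integers of a non-archimedean local field with residue field $\Fq$. The Hall algebra of finite $\cO$-modules is the ring $\Lambda$ of symmetric functions. Three results make up the classical theory. The isomorphism with $\Lambda$ is a limit of the Satake isomorphisms of the groups $GL_n$. It sends modules to Hall--Littlewood functions, which are given by an explicit sum over the symmetric group \cite{Mac}. Finally, it sends intersection complexes of nilpotent orbits to Schur functions \cite{Lus81}.

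Young \cite{You} attached to an exact category with duality a module over its Hall algebra. For finite $\cO$-modules the self-dual objects are the finite quadratic modules, that is, the discriminant forms of lattices. The structure constants of the Hall module $\mathcal{M}$ count their isotropic submodules. In equal characteristic the objects are nilpotent representations of the Jordan quiver in which the loop is self-adjoint. This basic example is not covered by van Leeuwen's work \cite{vL}, where the loop is skew-adjoint. Nor is it covered by the canonical bases of Enomoto \cite{Eno} and Varagnolo--Vasserot \cite{VV}, whose quivers have neither loops nor fixed vertices. The underlying $p$-adic problem is the harmonic analysis of symmetric matrices, begun by Hironaka \cite{Hir88}. Its alternating and unramified hermitian analogues are solved by Hall--Littlewood polynomials \cite{HS}, \cite{Hir99}. The space $GL_n/O_n$, however, is excluded from the general theory of \cite{Sak}, and a conjecture of Jacquet \cite{Jac} relates it to the metaplectic double cover of $GL_n$.

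In this paper we prove the analogues of all three classical results. Let $\cF_n$ be the $n$th wedge space of $U_v(\widehat{\mathfrak{sl}}_2)$, introduced by Kashiwara, Miwa and Stern \cite{KMS}. It is a module over the spherical Hecke algebra $Z$ of $GL_n$. Our main result, Theorem \ref{thm:main}, is an isomorphism of $Z$-modules
\[
\cS:\ C_c\big(GL_n(\cO)\backslash \{\text{non-degenerate symmetric matrices}\}\big)\xrightarrow{\ \sim\ }\cF_n\otimes_Z\cF_n .
\]
On orbits it is given by a formula of Macdonald type; see Theorem \ref{thm:satake}. On intersection complexes it is given by
\[
\cS(\IC_{\lambda,\chi})=S_\mu\, G(\alpha)\otimes G(\beta),\qquad \lambda=\alpha+\beta+2\mu .
\]
Here $S_\mu$ is a Schur polynomial, $\alpha$ and $\beta$ are $2$-restricted, the local system $\chi$ records the parities of $\alpha$, and $G$ is the canonical basis of Leclerc and Thibon \cite{LT}. The singularities of symmetric matrices are therefore governed by two copies of the quantum group of $GL_n$ at quantum characteristic two, glued along the Frobenius twist.

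Section \ref{sec:wedge} contains the algebra. In Section \ref{sec:hecke} we construct $\cS$. The main point is that the intertwining operators of the space of symmetric matrices are the tensor square of those of the wedge space. In Section \ref{sec:ic} we show that Verdier duality corresponds to the bar involution of the two factors, and deduce the main theorem. In Section \ref{sec:hall} we let $n$ tend to infinity. Theorem \ref{thm:hall} identifies $\mathcal{M}$ with $\cF\otimes_\Lambda\cF$, where $\cF$ is the Fock space. In particular, $\mathcal{M}$ carries two commuting actions of quantum affine $\mathfrak{sl}_2$ which commute with the Hall algebra.

The closest earlier result is due to Corato-Zanarella \cite{CZ}. He used straightening relations to prove Hironaka's conjecture that the source of $\cS$ is free of rank $4^n$ over $Z$. We recover this, and our relations in two variables are Iwahori level counterparts of his. Chen and Yi \cite{CY} proved pointwise purity for the complexes $\IC_{\lambda,\chi}$, extending the theory of Lusztig and Vogan \cite{LV} to loop spaces. The labels $(\alpha,\beta,\mu)$ have the same shape as those in the Springer correspondence of Chen, Vilonen and Xue \cite{CVX}, where Hecke algebras at $-1$ appear after Fourier transform. The wedge space is known to describe unramified Whittaker functions on the metaplectic cover \cite{BBBG}. Thus $\cS$ can be read as an unramified local form of Jacquet's conjecture; see also \cite{CO}. We do not use metaplectic groups, and we do not address the matching of orbital integrals.

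\textbf{Notations and assumptions:} The number $q$ is odd. We put $R=\ZZ[v,v^{-1}]$; in any statement about functions, $v=q^{-1/2}$. We write $W$ for the symmetric group on $n$ letters, $s_i$ for its simple reflections and $w_0$ for its longest element. Put $N=\binom n2$ and $\rho=(0,1,\dots,n-1)$, and let $\epsilon_i$ be the standard basis of $\ZZ^n$. The \emph{steps} of $a\in\ZZ^n$ are the differences $a_{i+1}-a_i$. We call $a$ \emph{increasing} if its steps are non-negative, and \emph{restricted} if $a_1$ and all steps lie in $\{0,1\}$. We write $b\succeq a$, and call $b$ \emph{higher} than $a$ if moreover $b\neq a$, when $b-a$ is a sum of vectors $\epsilon_i-\epsilon_{i+1}$. Only finitely many increasing vectors are higher than a given one.

\section{The wedge space and its tensor square}
\label{sec:wedge}

\subsection{The affine Hecke algebra}
Let $\mathcal{H}$ be the $R$-algebra generated by $H_1,\dots,H_{n-1}$ and commuting elements $z_1^{\pm1},\dots,z_n^{\pm1}$, subject to the braid relations and
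\[
(H_i-v^{-1})(H_i+v)=0,\qquad H_iz_iH_i=z_{i+1},\qquad H_iz_j=z_jH_i\quad (j\neq i,i+1).
\]
Its centre is $Z=R[z_1^{\pm1},\dots,z_n^{\pm1}]^W$. Put $\KK=\QQ(v,z_1,\dots,z_n)$ and
\[
\Delta=\prod_{i<j}(z_j-z_i),\qquad \Delta_v=\prod_{i<j}(z_j-v^2z_i),\qquad J(g)=\sum_{w\in W}w(g/\Delta).
\]
The Schur polynomials $S_\mu=J(z^{\mu+\rho})$, with $\mu$ increasing, are an $R$-basis of $Z$.

For an $\mathcal{H}$-module $E$, the localization $E_\gen=E\otimes_Z\KK^W$ is a $\KK$-vector space. It carries a semilinear action of $W$ \cite{Lus89}, determined by
\[
H_i+v=(1+s_i)\circ\frac{v^{-1}z_{i+1}-vz_i}{z_{i+1}-z_i}.
\]
A vector is fixed by $s_i$ if and only if $H_i$ acts on it by $v^{-1}$. Hence $(H_i+v)\xi$ is always fixed, and $(z_{i+1}-v^2z_i)\xi$ is fixed whenever $H_i\xi=-v\xi$. The symmetrizer
\begin{equation}
\label{eq:p}
p=\sum_{w\in W}v^{2N-\ell(w)}H_w=\sum_{w\in W}w\circ\frac{\Delta_v}{\Delta}
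\end{equation}
satisfies $pH_i=H_ip=v^{-1}p$.

Let $\sV$ be the free $R$-module with basis $u_a$, $a\in\ZZ^n$, and put $z_iu_a=u_{a+2\epsilon_i}$. It is an $\mathcal{H}$-module with
\[
H_iu_a=-vu_a\ \text{ if }a_i=a_{i+1},\qquad H_iu_a=u_{s_ia}\ \text{ if }a_i=a_{i+1}+1 .
\]
Indeed, $\sV$ is induced from the module over the finite Hecke algebra spanned by the $u_a$ with $a\in\{0,1\}^n$ \cite{KMS}. The vectors
\begin{equation}
\label{eq:y}
y_a=\begin{cases}u_a+v\,u_{s_ia}&\text{if }a_{i+1}=a_i+1,\\ u_a-v^2u_{s_ia}&\text{if }a_{i+1}=a_i+2\end{cases}
\end{equation}
are fixed by $s_i$.

Let $\sU=\sV\otimes_{R[z^{\pm1}]}\sV$, and write $x\cdot y$ for its pure tensors. We give $\sU_\gen=\sV_\gen\otimes_\KK\sV_\gen$ the diagonal action of $W$. The \emph{weight} of $z^\gamma$ is $2\gamma$, that of $u_a$ is $a$, and that of $u_a\cdot u_b$ is $a+b$. A linear form $l$ which is injective on $\ZZ^n$ defines valuations $\val_l$ on $\KK$, $\sV_\gen$ and $\sU_\gen$, by taking the least value of $l$ on the weights.

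\begin{Lem}
\label{lem:val}
For fixed $i$, the vectors $y_a$ span $\sV_\gen$ over $\KK$. Moreover, $\val_l(w\xi)=\val_{l\circ w}(\xi)$ for all $w\in W$ and all $\xi$ in $\sV_\gen$ or $\sU_\gen$.
\end{Lem}
\begin{proof}
Choose one $y_a$ for each class of $a$ modulo $2\ZZ^n$. The lowest terms of these vectors lie in distinct classes. Hence they form a basis, and
\[
\val_l\Big(\sum g_ay_a\Big)=\min_a\big(\val_l(g_a)+\val_l(y_a)\big).
\]
The number $\val_l(y_a)=\min\{l(a),l(s_ia)\}$ does not change when $l$ is replaced by $l\circ s_i$. Since $y_a$ is fixed by $s_i$, the claim follows for $w=s_i$, and hence for all $w$. For $\sU_\gen$ use the basis $y_a\cdot y_b$.
\end{proof}

\subsection{The wedge space}
The wedge space is the $Z$-module $\cF_n=p\sV$. Put $\ket a=pu_a$. This subsection recalls results of \cite{KMS} and \cite{LT} in the form that we need; their parameter is our $-v^{-1}$.

If $g$ is a Laurent polynomial fixed by $s_i$, then
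\begin{equation}
\label{eq:straight}
p(gu_a)=0\ \text{ if }a_i=a_{i+1},\qquad p(gu_a)=v\,p(gu_{s_ia})\ \text{ if }a_i=a_{i+1}+1 .
\end{equation}
These are the straightening relations of \cite{KMS}. They show that every $\ket b$ lies in the $\ZZ[v]$-span $\mathcal{L}$ of the vectors $\ket a$ with $a$ strictly increasing. For such $a$,
\begin{equation}
\label{eq:lead}
\ket a=u_a+\text{higher terms}.
\end{equation}
To see this, apply Lemma \ref{lem:val} to \eqref{eq:p}, taking $l$ with decreasing coefficients. The term indexed by $w$ has valuation $l(wa)$, and this exceeds $l(a)$ unless $w=1$. In particular, these $\ket a$ are a basis of $\cF_n$.

\begin{Lem}
\label{lem:modv}
Let $\alpha$ be restricted and $g\in\ZZ[z^{\pm1}]$. Then
\[
p(gu_{\alpha-\rho})\equiv J(g)\ket{\alpha+\rho}\pmod{v\mathcal{L}}.
\]
The vectors $S_\mu\ket{\alpha+\rho}$ are a $\ZZ[v]$-basis of $\mathcal{L}$, and $S_\mu\ket{\alpha+\rho}\equiv\ket{\alpha+2\mu+\rho}$ modulo $v\mathcal{L}$.
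\end{Lem}
\begin{proof}
The steps of $\alpha-\rho$ are $0$ or $-1$. By \eqref{eq:straight}, the map $g\mapsto p(gu_{\alpha-\rho})$ modulo $v\mathcal{L}$ kills every $g$ fixed by some $s_i$. It therefore factors through $J$. It is linear over symmetric polynomials and sends $z^\rho$ to $\ket{\alpha+\rho}$. This proves the first congruence, and $g=z^{\mu+\rho}$ gives the second. Every strictly increasing vector is uniquely of the form $\alpha+2\mu+\rho$, so the basis statement follows from \eqref{eq:lead}.
\end{proof}

Let $m(a)$ be the number of pairs $i<j$ with $a_i\equiv a_j \pmod 2$. Define $r:\sV\to\sV$, antilinear with respect to $v\mapsto v^{-1}$, by
\[
r(u_a)=(-v)^{m(a)}u_{w_0a}.
\]
Then $rz_i=z_{n+1-i}\,r$. We also have $rH_i=H_{n-i}^{-1}\,r$, as one checks on the generators $u_a$, $a\in\{0,1\}^n$. It follows that $rs_i=s_{n-i}r$ and $rp=v^{-2N}pr$. Therefore
\[
\overline{x}=v^Nr(x)
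\]
is an antilinear involution of $\cF_n$ which commutes with each $S_\mu$. It is the involution of Leclerc and Thibon, and it is unitriangular in the basis $\ket a$. For each increasing $\alpha$ there is thus a unique element \cite{LT}
\[
G(\alpha)=\overline{G(\alpha)}\ \in\ \ket{\alpha+\rho}+\sum_{a\succ\alpha+\rho}v\ZZ[v]\ket a .
\]
This is the basis $G^-$ of \cite{LT}. Its coefficients are parabolic affine Kazhdan--Lusztig polynomials. Lemma \ref{lem:modv} gives the Leclerc--Thibon identity $G(\alpha+2\mu)=S_\mu G(\alpha)$ for restricted $\alpha$.

\subsection{The tensor square}
A \emph{word} is a pair $[k,\chi]$ with $k\in\ZZ^n$ and $\chi\in\{0,1\}^n$. Its $i$th \emph{letter} is $(k_i,\chi_i)$. We identify words with the standard $R$-basis of $\sU$ by
\begin{equation}
\label{eq:word}
u_a\cdot u_b=[k,\chi],\qquad k=a+b,\qquad \chi_i\equiv a_i+\#\{j<i:\ k_j\equiv k_i\}\pmod 2 .
\end{equation}
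Thus $z_i$ adds $2$ to $k_i$ and leaves $\chi$ alone.

\begin{Def}
A word $[\lambda,\chi]$ is normal if $\lambda$ is increasing and $\chi_i=\chi_{i+1}$ whenever $\lambda_i=\lambda_{i+1}$.
\end{Def}

Every word is uniquely $z^{\mu+\rho}u_{\alpha-\rho}\cdot u_{\beta-\rho}$ with $\alpha,\beta$ restricted and $\mu\in\ZZ^n$. Explicitly,
\begin{equation}
\label{eq:label}
\lambda=\alpha+\beta+2\mu,\qquad \chi_i\equiv\alpha_i+\#\{j<i:\ \lambda_j\not\equiv\lambda_i\}\pmod 2 .
\end{equation}
Comparing steps shows that the word is normal if and only if $\mu$ is increasing.

Put $\cW_n=\cF_n\otimes_Z\cF_n$, with the bar involution acting on both factors. For a normal word define
\[
e_{\lambda,\chi}=S_\mu\ket{\alpha+\rho}\otimes\ket{\beta+\rho},\qquad G_{\lambda,\chi}=S_\mu G(\alpha)\otimes G(\beta).
\]
By Lemma \ref{lem:modv}, the $e_{\lambda,\chi}$ are an $R$-basis of $\cW_n$, and $\cW_n$ is free of rank $4^n$ over $Z$. The bar involution is unitriangular in this basis, and
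\[
G_{\lambda,\chi}=\overline{G_{\lambda,\chi}}\ \in\ e_{\lambda,\chi}+\sum_{\nu\succ\lambda,\ \psi}v\ZZ[v]\,e_{\nu,\psi}.
\]
The map $x\otimes y\mapsto x\cdot y$ sends $e_{\lambda,\chi}$ to $[\lambda+2\rho,\chi]$ plus higher terms. It is therefore injective, and we use it to regard $\cW_n$ as a submodule of $\sU$.

For $u\in\sU$ put
\[
\kappa(u)=\sum_{w\in W}w\Big(\frac{\Delta_v^2}{\Delta}\,u\Big).
\]
Define also an antilinear map $r_\sU(x\cdot y)=(-v)^{-N}r(x)\cdot r(y)$.

\begin{Prop}
\label{prop:kappa}
The map $\kappa$ takes values in $\cW_n$ and satisfies $\overline{\kappa(u)}=v^{-N}\kappa(r_\sU u)$. For a normal word,
\[
\kappa[\lambda,\chi]\ \in\ e_{\lambda,\chi}+\sum_{\nu\succeq\lambda,\ \psi}v\ZZ[v]\,e_{\nu,\psi}.
\]
\end{Prop}
\begin{proof}
Let $\Omega=\prod_{i<j}(z_j\otimes1-1\otimes z_i)$. The product $\prod_{i<j}(z_{w(j)}-z_{w'(i)})$ vanishes unless $w=w'$, and then it equals $w(\Delta)$. By \eqref{eq:p}, this gives
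\begin{equation}
\label{eq:casimir}
\kappa(x\cdot y)=(p\otimes p)\big(\Omega\,(x\otimes y)\big)\in\cW_n .
\end{equation}
Now take $x=z^{\mu+\rho}u_{\alpha-\rho}$ and $y=u_{\beta-\rho}$. Then \eqref{eq:casimir} has coefficients in $\ZZ[v]$. By Lemma \ref{lem:modv}, it is congruent modulo $v$ to $\ket{\alpha+\rho}\otimes\ket{\beta+\rho}$ multiplied by $(J\otimes J)(\Omega\,(z^{\mu+\rho}\otimes1))$. The same vanishing shows that this factor is $J(z^{\mu+\rho})=S_\mu$.

Let $l$ have decreasing coefficients. The polynomials $\Delta$ and $\Delta_v$ both have valuation $l(2\rho)$ for every $l\circ w$. Lemma \ref{lem:val} therefore gives $\val_l\kappa[\lambda,\chi]\geq l(\lambda+2\rho)$. As $l$ is arbitrary, only $\nu\succeq\lambda$ can occur.

Finally, the bar involution of $\cW_n$ is the restriction of $v^{2N}(-v)^Nr_\sU$. The map $r_\sU$ conjugates the action of $w$ to that of $w_0ww_0$, and it multiplies $\Delta_v^2/\Delta$ by $(-1)^Nv^{-4N}$. This gives the formula for $\overline{\kappa(u)}$.
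\end{proof}

\section{The Hecke module of symmetric matrices}
\label{sec:hecke}

\subsection{Iwahori orbits}
Let $F$ be the fraction field of $\cO$ and $\varpi$ a uniformizer. Let $\eta$ be the quadratic character of $\Fq^\times$, and put $\omega=\eta(-1)$. The group $GL_n(F)$ acts by $x\mapsto gxg^T$ on the set $X$ of invertible symmetric matrices. We think of $x\in X$ as the Gram matrix of a basis $b_1,\dots,b_n$. Let $K=GL_n(\cO)$, and let $I\subset K$ consist of the matrices which are lower triangular modulo $\varpi$. An $I$-orbit is then an isometry class of a quadratic lattice $L$ with a complete flag in $L/\varpi L$.

The algebra $\mathcal{H}$ acts on compactly supported $I$-invariant functions on $X$. The operator $v^{-1}H_i$ sums a function over the $q$ flags that differ from a given one in the $i$th place. Let $\Pi$ be push-forward along the change of basis $(b_1,\dots,b_n)\mapsto(\varpi b_n,b_1,\dots,b_{n-1})$. Then
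\begin{equation}
\label{eq:z}
z_i=H_{i-1}\cdots H_1\,\Pi\,H_{n-1}^{-1}\cdots H_i^{-1}.
\end{equation}
On $K$-invariant functions, $Z$ acts as the spherical Hecke algebra.

Every $I$-orbit contains a monomial matrix. The orbits are classified by the following invariants \cite{SH}: the underlying involution $\pi\in W$; the valuation $k_i=k_{\pi(i)}$ of the entry in row $i$; and, for each fixed point $i$ of $\pi$, the value $\varepsilon_i$ of $\eta$ on the unit part of that entry. For a matrix $x$ set
\[
d(x)=\Big\lfloor\tfrac{n+1}{2}\val\det x\Big\rfloor-\big[\Sym_n(\cO):\{Yx+xY^T\ \vert\ Y\in\operatorname{Lie}I\}\big],
\]
where the bracket is the relative length of two lattices. This is the dimension of the orbit, up to a shift. It depends only on $(\pi,k)$ and is preserved by $\Pi$.

A \emph{label} is a triple $x=(\pi,k,\chi)$, where $\chi_i\in\{0,1\}$ is given for each fixed point $i$ of $\pi$. Put $|\chi|=\sum\chi_i$. Let $\delta_x$ be the function which takes the value
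\[
\omega^{\lfloor|\chi|/2\rfloor}\,v^{d(x)}\prod_i\varepsilon_i^{\chi_i}
\]
on the orbit $(\pi,k,\varepsilon)$, for every $\varepsilon$, and vanishes elsewhere. These functions form a basis. Labels with $\pi=1$ are words. The group $W$ acts on labels by permuting positions.

\begin{Lem}
\label{lem:rules}
The following rules hold.
\begin{enumerate}
\item $\Pi\delta_x=\delta_{x'}$, where $x'$ is obtained by moving the last position to the front. Its valuation increases by $2$ if it is a fixed point. Otherwise its valuation and that of its partner increase by $1$.
\item If $\pi(i)\neq i+1$ and $(k_i,\pi(i))>(k_{i+1},\pi(i+1))$ lexicographically, then $H_i\delta_x=\delta_{s_ix}$.
\item If $i,i+1$ are fixed points with $k_i=k_{i+1}$ and $\chi_i\neq\chi_{i+1}$, then $H_i\delta_x=-v\delta_x$.
\item Let $c=\delta_x$ with $\pi(i)=i+1$. Let $A$ and $B$ be the basis vectors obtained by replacing this transposition with two fixed points of the same valuation, with $\chi_i=\chi_{i+1}=0$ and $\chi_i=\chi_{i+1}=1$ respectively. Then $H_ic=A+B+vc$, and $H_i$ acts by $v^{-1}$ on $A+vc$ and on $B+vc$.
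\end{enumerate}
\end{Lem}
\begin{proof}
The first rule is immediate. The others concern the projective line of flags which agree with a given flag outside the $i$th place.

For (2), take a monomial representative $x$ and $t\in\cO$. Consider the endomorphism which sends
\[
b_{i+1}\mapsto tb_i,\qquad b_{\pi(i)}\mapsto-t\,\frac{x_{i,\pi(i)}}{x_{i+1,\pi(i+1)}}\,b_{\pi(i+1)}
\]
and kills the other basis vectors. It is skew-adjoint, and the hypothesis makes it strictly triangular modulo $\varpi$. Its Cayley transform is an isometry in $I$ which translates the projective line by $t$. Hence the $q$ other flags lie in a single orbit. This is the orbit obtained by interchanging $i$ and $i+1$, and its dimension is one greater.

In (3) and (4), the projective line is that of a non-degenerate binary form $Q$ over $\Fq$. Isotropic lines give the transposition, and anisotropic lines give two fixed points with $\varepsilon_i=\eta(Q)$. Rule (3) is the identity $\sum_{\mathbb{P}^1}\eta(Q)=0$. For (4), note that $Q$ has two isotropic lines if $\varepsilon_i\varepsilon_{i+1}=\omega$ and none otherwise. Because of the factor $\omega^{\lfloor|\chi|/2\rfloor}$, the functions $A+vc$ and $B+vc$ are constant along the projective line. They are equal if $Q$ is split and opposite if it is not. Summing $c$ along the line gives $(H_i+v)c=A+B+2vc$.
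\end{proof}

These rules determine the action, and their coefficients do not depend on $F$. They therefore define an $\mathcal{H}$-module $M$, free over $R$ on the $\delta_x$, which specializes to the module of functions for every $F$. An identity in $M$ can be checked after specialization to all $q$.

The $K$-orbits on $X$ are given by Jordan splittings. An orbit is specified by an increasing vector $\lambda$ and, for each maximal interval $P$ on which $\lambda$ is constant, a quadratic space $Q_P$ over $\Fq$ of dimension $|P|$. For a normal word $[\lambda,\chi]$, let $f_{\lambda,\chi}$ be the $K$-invariant function supported on the orbits of type $\lambda$, with value
\[
\omega^{\lfloor|\chi|/2\rfloor}\,v^{d(\lambda)}\prod_P\eta(\det Q_P)^{\chi_P}.
\]
Here $d(\lambda)$ refers to the diagonal matrix with valuations $\lambda$, whose $I$-orbit is open in its $K$-orbit. Thus $f_{\lambda,\chi}$ is $\delta_{[\lambda,\chi]}$ plus a sum of terms $v^{d(\lambda)-d(x)}\delta_x$ over smaller orbits. The $f_{\lambda,\chi}$ form an $R$-basis of the submodule $M^K\subset M$ on which every $H_i$ acts by $v^{-1}$.

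Let $\sigma_P$ be the operator on the span of the $f_{\lambda,\chi}$ which changes the value of $\chi$ on $P$, and put
\[
\mathcal{N}_\lambda=\prod_P\ \prod_{1\leq j<|P|/2}(1-v^{4j})\ \cdot\prod_{|P|\text{ even}}(1-v^{|P|}\sigma_P).
\]

\begin{Lem}
\label{lem:norm}
For a normal word, $p\,\delta_{[\lambda,\chi]}=\mathcal{N}_\lambda f_{\lambda,\chi}$.
\end{Lem}
\begin{proof}
The operator $p$ is $q^{-N}$ times the sum over all flags. The Jordan splitting induces a filtration of $L/\varpi L$ with quotients $Q_P$. A flag lies in the support of $\delta_{[\lambda,\chi]}$ exactly when it is in general position to this filtration and induces on each $Q_P$ a flag of non-degenerate subspaces. Given the induced flags, there are $q^{N-\sum\binom{|P|}2}$ such flags.

For each of the $2^{|P|-1}$ admissible sequences of signs, $Q_P$ has $|O(Q_P)|/2^{|P|}$ non-degenerate flags. Hence $p\,\delta_{[\lambda,\chi]}$ is $f_{\lambda,\chi}$ multiplied by $\prod_Pq^{-\binom{|P|}2}|SO(Q_P)|$. Now insert the orders of the finite orthogonal groups. For even $|P|$ these involve the sign $\omega^{|P|/2}\eta(\det Q_P)$, and multiplication by this sign is $\sigma_P$.
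\end{proof}

\subsection{The Satake transform}
The aim of this subsection is the following result.

\begin{Thm}
\label{thm:satake}
There is an injective $Z$-linear map $\cS:M^K\to\cW_n$ such that, for every normal word,
\[
\cS(\mathcal{N}_\lambda f_{\lambda,\chi})=\sum_{w\in W}w\Big(\prod_{i<j}\frac{(z_j-v^2z_i)^2}{z_j-z_i}\;[\lambda,\chi]\Big).
\]
Moreover, $\cS(f_{\lambda,\chi})\in e_{\lambda,\chi}+\sum_{\nu\succeq\lambda,\,\psi}v\ZZ[v]\,e_{\nu,\psi}$.
\end{Thm}

We first map words to $M$. Call $k$ \emph{nearly increasing} if $k_j\geq k_i-1$ for all $i<j$.

\begin{Lem}
\label{lem:bernstein}
There is an injective $R[z^{\pm1}]$-linear map $\theta:\sU\to M$ such that $\theta[k,\chi]=\delta_{[k,\chi]}$ whenever $k$ is nearly increasing.
\end{Lem}
\begin{proof}
Suppose that $k_j>k_i$ for all $j>i$ and $k_j<k_i+2$ for all $j<i$. By rules (1) and (2), the operator \eqref{eq:z} moves the $i$th letter to the end, rotates it to the front, and moves it back to position $i$. Thus $z_i\delta_{[k,\chi]}=\delta_{[k+2\epsilon_i,\chi]}$.

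If $k$ is nearly increasing, this applies successively to $z_n,z_{n-1},\dots,z_j$, for any $j$, and the result is again nearly increasing. Hence $z^\gamma\delta_{[k,\chi]}=\delta_{[k+2\gamma,\chi]}$ for all increasing $\gamma$ with non-negative entries. We may therefore define $\theta[k,\chi]=z^{-\gamma}\delta_{[k+2\gamma,\chi]}$, for any such $\gamma$ with large steps. The same translation turns a linear relation among the $\theta[k,\chi]$ into one among distinct basis vectors, so $\theta$ is injective.
\end{proof}

\begin{Prop}
\label{prop:square}
The map $\Theta=\Delta_v^{-1}\theta:\sU_\gen\to M_\gen$ is $W$-equivariant.
\end{Prop}
\begin{proof}
Fix $i$ and put $t=z_{i+1}-v^2z_i$. The polynomial $\Delta_v/t$ is fixed by $s_i$. By Lemma \ref{lem:val}, it suffices to prove that $t^{-1}\theta(y_a\cdot y_b)$ is fixed by $s_i$ for all vectors $y_a,y_b$ in \eqref{eq:y}.

In each case below, the formula \eqref{eq:word} shows that all words occurring in $y_a\cdot y_b$ have the same letters outside the positions $i,i+1$. We omit these letters from the notation. Multiplying by a monomial fixed by $s_i$, we may assume that their valuations are strictly increasing and far from those in positions $i,i+1$.

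If the $i$th steps of $a$ and $b$ are both $2$, then
\[
y_a\cdot y_b=t^2\,[(k,\chi)(k,\chi')]\quad\text{with }\chi\neq\chi'.
\]
The claim follows from rule (3).

If one step is $1$ and the other is $2$, then
\[
y_a\cdot y_b=t\,\big([(k,\chi)(k+1,\chi')]+v\,[(k+1,\chi')(k,\chi)]\big).
\]
Both words are nearly increasing. By rule (2), $\theta$ maps the sum in parentheses into the image of $H_i+v$.

Suppose that both steps are $1$. Let $A_k,B_k,c_k$ be the vectors of rule (4) with valuation $k$. Then, up to interchanging $A$ and $B$,
\begin{equation}
\label{eq:mixed}
\theta(y_a\cdot y_b)=z_{i+1}A_k+v(A_{k+1}+B_{k+1})+v^2z_iB_k .
\end{equation}
By \eqref{eq:z} we have $z_iH_i=H_{i-1}\cdots H_1\Pi H_{n-1}^{-1}\cdots H_{i+1}^{-1}$. Rules (1) and (2) then give $z_iH_ic_k=c_{k+1}$. Using rule (4) twice,
\begin{align*}
z_{i+1}c_k=H_ic_{k+1}&=A_{k+1}+B_{k+1}+vz_iH_ic_k\\
&=A_{k+1}+B_{k+1}+vz_i(A_k+B_k)+v^2z_ic_k .
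\end{align*}
It follows that \eqref{eq:mixed} equals $t\,(A_k+vc_k)$. The vector $A_k+vc_k$ is fixed by $s_i$, again by rule (4).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:satake}]
Proposition \ref{prop:square} and \eqref{eq:p} give, for all $u\in\sU$,
\[
p\,\theta(u)=\sum_ww\,\Theta\Big(\frac{\Delta_v^2}{\Delta}u\Big)=\Theta(\kappa(u))\quad\text{in }M_\gen .
\]
Extend scalars to $\QQ(v)$ and let $u$ run over the normal words. The vectors $p\,\theta(u)$ are then a basis of $M^K$, by Lemma \ref{lem:norm}. The vectors $\kappa(u)$ are a basis of $\cW_n$, by Proposition \ref{prop:kappa}. The map $\Theta$ is injective by Lemma \ref{lem:bernstein}. Hence $M^K$ embeds in $M_\gen$, and $\Theta$ is a $Z$-linear isomorphism from $\cW_n\otimes\QQ(v)$ to $M^K\otimes\QQ(v)$. Let $\cS$ be its inverse. Then
\begin{equation}
\label{eq:Sp}
\cS(p\,\theta(u))=\kappa(u)\qquad\text{for all }u\in\sU .
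\end{equation}
This contains the stated formula.

Write $\cS(f_{\lambda,\chi})=\sum_{\nu\succeq\lambda,\,\psi}c_{\nu,\psi}e_{\nu,\psi}$. Since $\mathcal{N}_\lambda\equiv1$ modulo $v$, the coefficients are regular at $v=0$, and the sum specializes there to $e_{\lambda,\chi}$. It remains to prove that $c_{\nu,\psi}\in R$. If $\lambda$ is strictly increasing, then $\mathcal{N}_\lambda=1$ and there is nothing to prove.

In general, take $\mu$ with very large steps. The Littlewood--Richardson rule shows that $S_\mu e_{\nu,\psi}$ is $e_{\nu+2\mu,\psi}$ plus an integer combination of higher terms. By triangularity,
\[
S_\mu f_{\lambda,\chi}=\sum_{\xi\succeq\lambda+2\mu,\ \phi}a_{\xi,\phi}f_{\xi,\phi},
\]
and $a_{\xi,\phi}\in R$ because $M^K$ is a $Z$-module. Apply $\cS$ and compare coefficients of $e_{\nu+2\mu,\psi}$. On the right, only those $\xi$ with $\lambda+2\mu\preceq\xi\preceq\nu+2\mu$ contribute. They lie within bounded distance of $2\mu$, so they are strictly increasing, and the coefficient lies in $R$. On the left, the coefficient is $c_{\nu,\psi}$ plus an integer combination of coefficients $c_{\nu',\psi'}$ with $\nu'\prec\nu$. Induction on $\nu$ completes the proof.
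\end{proof}

\section{Intersection complexes on symmetric matrices}
\label{sec:ic}

\subsection{The main theorem}
In this section $\cO=\Fq[[\varpi]]$. For $h>m\geq0$, the integral matrices with $\val\det=m$ form a subvariety of $\Sym_n(\cO/\varpi^h)$. Their $I$-orbits and $K$-orbits are pulled back from this variety. We use the Grothendieck group of $I$-equivariant Weil $\overline{\QQ}_\ell$-complexes on it, which does not depend on $h$. Non-integral matrices are reached by scaling. We refer to \cite{LV} and \cite{CY} for this formalism.

The resulting group is $M\otimes_R\mathbf{R}$, where $\mathbf{R}=\ZZ[\overline{\QQ}_\ell^\times]$ records Frobenius eigenvalues and $v=q^{-1/2}$. The ring $\mathbf{R}$ is free over $R$. The vector $\delta_x$ is the class of a rank one local system extended by zero, and so is $f_{\lambda,\chi}$. Let $\IC_{\lambda,\chi}$ be the class of the intersection complex which extends $f_{\lambda,\chi}$ to the closure of its $K$-orbit. Every simple $K$-equivariant perverse sheaf is of this form.

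\begin{Thm}
\label{thm:main}
The class $\IC_{\lambda,\chi}$ lies in $M^K$ and does not depend on $q$. The map $\cS:M^K\to\cF_n\otimes_Z\cF_n$ is an isomorphism, and
\[
\cS(\IC_{\lambda,\chi})=S_\mu\,G(\alpha)\otimes G(\beta),
\]
where $\alpha,\beta,\mu$ are determined by \eqref{eq:label}.
\end{Thm}

Let $D$ be Verdier duality, normalized so that the class of an intersection complex with leading term $\delta_x$ is self-dual. It inverts Frobenius eigenvalues. It commutes with $H_i+v$, which is pull-back followed by push-forward along a $\mathbb{P}^1$-bundle. It also commutes with $\Pi$, which is induced by a linear closed embedding and preserves $d$.

Put $\Psi=H_{w_0}D$. Then
\begin{equation}
\label{eq:Psi}
\Psi H_i=H_{n-i}^{-1}\Psi,\qquad \Psi z_i=z_{n+1-i}\Psi .
\end{equation}
For the second identity, $D$ conjugates $z_n$ to $H_{n-1}^{-1}\cdots H_1^{-1}\Pi=H_{w_0}^{-1}z_1H_{w_0}$. The other cases follow from $H_iz_iH_i=z_{i+1}$.

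\subsection{The Verdier dual of a word}
The geometric input to Theorem \ref{thm:main} is the following formula.

\begin{Prop}
\label{prop:dual}
For all $u\in\sU$ we have $\Psi\,\theta(u)=\theta(r_\sU u)$.
\end{Prop}

We begin with $k=0$, where the underlying variety is that of invertible symmetric matrices over $\Fq$. Write $\delta_\chi=\delta_{[0,\chi]}$. By \eqref{eq:word}, $r_\sU[0,\chi]=(-v)^{e(\chi)}[0,\chi^*]$, where
\[
\chi^*_i\equiv\chi_{n+1-i}+n-1\pmod 2,\qquad e(\chi)=2m(\chi+\rho)-N .
\]

\begin{Lem}
\label{lem:finite}
The difference $\xi_\chi=\Psi\delta_\chi-(-v)^{e(\chi)}\delta_{\chi^*}$ is zero.
\end{Lem}
\begin{proof}
We use induction on $n$; the cases $n\leq1$ are trivial.

\emph{Step 1: labels with one transposition.} For $\chi'\in\{0,1\}^{n-2}$, let $c_i(\chi')$ and $o(\chi')$ be the basis vectors with $k=0$ whose involutions are $(i\ \,i+1)$ and $(1\ n)$, and which carry $\chi'$ on the fixed points. We claim that
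\begin{equation}
\label{eq:ci}
\Psi c_i(\chi')=(-v)^{e(\chi')}H_{n-i}\,c_{n-i}(\chi'^*).
\end{equation}
The matrices with $x_{11}=\dots=x_{1,n-1}=0$ form a smooth closed subvariety. Taking the middle block maps it smoothly onto the invertible symmetric matrices of size $n-2$. This map identifies orbits and is compatible with $H_2,\dots,H_{n-2}$. Let $w_0'$ be the longest permutation of $\{2,\dots,n-1\}$. Induction gives
\[
Do(\chi')=(-v)^{e(\chi')}H_{w_0'}^{-1}o(\chi'^*).
\]
By rule (2), $c_i(\chi')=H_{w_i}o(\chi')$, where $w_i=s_{i-1}\cdots s_1\,s_{i+1}\cdots s_{n-1}$. We have
\[
w_0=s_{n-i}\cdot w_{n-i}\cdot w_0'\cdot w_i^{-1},
\]
and the lengths add: $1+(n-2)+\binom{n-2}2+(n-2)=N$. Since $D$ conjugates $H_{w_i}$ to $(H_{w_i^{-1}})^{-1}$, equation \eqref{eq:ci} follows.

\emph{Step 2: each $H_j$ acts on $\xi_\chi$ by a scalar.} If $\chi_i\neq\chi_{i+1}$, then rule (3) and \eqref{eq:Psi} give $H_{n-i}\xi_\chi=-v\,\xi_\chi$.

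Suppose that $\chi_i=\chi_{i+1}$. Let $\tilde\chi$ be obtained by changing both of these entries, and $\chi'$ by deleting them. Then $m(\chi+\rho)$ exceeds the corresponding number for $\chi'$ by $n-2$, so that $e(\chi)=e(\tilde\chi)=e(\chi')-1$. Rule (4) reads $\delta_\chi+\delta_{\tilde\chi}=(H_i-v)c_i(\chi')$. Applying $\Psi$ and \eqref{eq:ci},
\[
\Psi(\delta_\chi+\delta_{\tilde\chi})=(-v)^{e(\chi')-1}(H_{n-i}-v)c_{n-i}(\chi'^*)=(-v)^{e(\chi)}(\delta_{\chi^*}+\delta_{\tilde\chi^*}).
\]
Hence $\xi_\chi=-\xi_{\tilde\chi}$. Rule (4) also shows that $H_i$ acts by $v^{-1}$ on $\delta_\chi-\delta_{\tilde\chi}$. It follows that $H_{n-i}$ acts by $v^{-1}$ on $\xi_\chi-\xi_{\tilde\chi}=2\xi_\chi$.

\emph{Step 3: conclusion.} If $\chi$ is neither constant nor alternating, then two adjacent generators act on $\xi_\chi$ by $v^{-1}$ and $-v$. The braid relation gives $(v+v^{-1})\xi_\chi=0$, so $\xi_\chi=0$.

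If $\chi$ is constant and $n\geq3$, changing its first two entries reduces us to that case. If $\chi$ is constant and $n=2$, then $\delta_\chi-\delta_{\tilde\chi}$ is a difference of two local systems on the whole variety, so it is self-dual. This gives $\xi_\chi=\xi_{\tilde\chi}$, and again $\xi_\chi=0$.

Finally, let $\chi$ be alternating. Then $\zeta=D\delta_\chi-\delta_\chi$ involves only labels with $\pi\neq1$, and it is killed by every $H_i+v$. If $\zeta\neq0$, choose a label $x$ in its support with $d(x)$ maximal, and choose $i$ with $\pi(i)>\pi(i+1)$. By rule (2) or (4), the coefficient of $\delta_x$ in $\zeta$ reappears in $(H_i+v)\zeta$ on a label of larger dimension. This is a contradiction. So $\delta_\chi$ is self-dual and $\Psi\delta_\chi=(-v)^N\delta_\chi$. Since $\chi^*=\chi$ and $e(\chi)=N$, we have $\xi_\chi=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dual}]
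By \eqref{eq:Psi} it suffices to treat words with $k\in\{0,1\}^n$. These are nearly increasing. Suppose that $(k_i,k_{i+1})=(1,0)$. Then $H_i$ interchanges these two letters, and $H_{n-i}^{-1}$ interchanges the corresponding letters of the reversed word. The numbers $m(a)$ and $m(b)$ do not change. We may therefore assume that $k=(1^{n_1},0^{n_0})$.

Consider the integral matrices with $\val\det=n_1$ whose first $n_1$ rows are divisible by $\varpi$. They form a smooth closed subvariety. Divide the first diagonal block by $\varpi$ and reduce both diagonal blocks modulo $\varpi$. This is a smooth map onto a product of two varieties of invertible symmetric matrices over $\Fq$, and it identifies orbits. Hence $D\delta_{[k,\chi]}$ is obtained by applying Lemma \ref{lem:finite} to the two blocks separately. The powers of $\omega$ are compatible with this, because the parity of $|\chi|$ on each block is preserved.

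Now write $H_{w_0}=H_wH_{w_0''}$, where $w_0''$ reverses each block and $w$ moves the first block past the second. The factor $H_{w_0''}$ is absorbed by Lemma \ref{lem:finite}, and $H_w$ interchanges the blocks by rule (2). The resulting word is the one occurring in $r_\sU[k,\chi]$. The scalars also agree. Indeed, two positions with $k_i\not\equiv k_j$ are counted by exactly one of $m(a)$ and $m(b)$, so they contribute nothing to $m(a)+m(b)-N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We have $Dp=v^{-2N}pD$ and $pH_{w_0}^{-1}=v^Np$. Proposition \ref{prop:dual} therefore gives
\[
D\big(p\,\theta(u)\big)=v^{-N}p\,\theta(r_\sU u).
\]
Compare this with \eqref{eq:Sp} and Proposition \ref{prop:kappa}. The vectors $p\,\theta(u)$ span $M^K$ over $\QQ(v)$, so $\cS$ intertwines $D$ with the bar involution. We extend $\cS$ linearly over $\mathbf{R}$; it remains injective.

Fix an embedding $\overline{\QQ}_\ell\subset\mathbb{C}$. Call an element of $\mathbf{R}$ \emph{small} if it is an integer combination of eigenvalues of absolute value less than one. By Gabber's purity theorem and the support condition \cite{BBD}, $\IC_{\lambda,\chi}-f_{\lambda,\chi}$ has small coefficients in the basis $f_{\nu,\psi}$. By Theorem \ref{thm:satake}, the bar-invariant element
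\[
\cS(\IC_{\lambda,\chi})-G_{\lambda,\chi}
\]
then has small coefficients in the basis $e_{\nu,\psi}$. The bar involution is unitriangular, so the coefficient of a lowest term is bar-invariant. A small bar-invariant element of $\mathbf{R}$ is zero. Hence $\cS(\IC_{\lambda,\chi})=G_{\lambda,\chi}$.

It follows that $\IC_{\lambda,\chi}$ has coefficients in both $\QQ(v)$ and $\mathbf{R}$, hence in $R$, and that they do not depend on $q$. Thus $\cS$ sends an $R$-basis of $M^K$ to an $R$-basis of $\cW_n$.
\end{proof}

Since $\cS$ is an isomorphism over $R$, it specializes to an isomorphism for every non-dyadic local field, of any characteristic. Recall that $S_\mu$ acts as convolution with the intersection complex of a Schubert variety in the affine Grassmannian. The next statement is thus a Steinberg tensor product theorem.

\begin{Cor}
\label{cor:steinberg}
Let $[\lambda,\chi]$ be a normal word such that $\lambda_{i+1}-\lambda_i\leq2$ for all $i$, with equality only if $\chi_i\neq\chi_{i+1}$. Then
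\[
S_\mu\,\IC_{\lambda,\chi}=\IC_{\lambda+2\mu,\chi}
\]
for every increasing $\mu$. Every intersection complex arises in this way. The structure constants of $Z$ in the basis of intersection complexes are Littlewood--Richardson coefficients, and $M^K$ is free of rank $4^n$ over $Z$.
\end{Cor}
\begin{proof}
The hypothesis says that the vector $\mu$ attached to $[\lambda,\chi]$ by \eqref{eq:label} is constant. Now apply Theorem \ref{thm:main}.
\end{proof}

\begin{Rem}
The complexes $\IC_{\lambda,\chi}$ are pointwise pure \cite{CY}. The coefficient of $v^{d(\lambda)-d(\nu)-j}f_{\nu,\psi}$ in $\IC_{\lambda,\chi}$ is therefore the multiplicity of the local system $\psi$ in the $j$th cohomology sheaf along the orbit $\nu$. To compute it, one expands $G(\alpha)$ and $G(\beta)$ as in \cite{LT} and inverts the triangular matrix of Theorem \ref{thm:satake}.
\end{Rem}

\begin{Ex}
Let $n=3$, $\lambda=(0,1,2)$ and $\chi=0$. Then $\alpha=(0,1,1)$, $\beta=(0,0,1)$ and $\mu=0$, so $G_{\lambda,\chi}=\ket{0,2,3}\otimes\ket{0,1,3}$. Straightening \eqref{eq:casimir} gives
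\[
\cS(f_{\lambda,0})=\ket{0,2,3}\otimes\ket{0,1,3}-v^2\,\ket{0,1,2}\otimes\ket{1,2,3}.
\]
The last tensor is $\cS(f_{(1,1,1),0})$. Hence $\IC_{\lambda,0}=f_{\lambda,0}+v^2f_{(1,1,1),0}$ is the class of the constant sheaf. This agrees with the geometry: the transverse singularity is the cone of rank one nilpotent symmetric $3\times3$ matrices, a cyclic quotient of the plane.
\end{Ex}

\section{Application to Hall modules}
\label{sec:hall}

A finite quadratic module is a finite $\cO$-module $E$ with a non-degenerate symmetric pairing to $F/\cO$. The Hall module $\mathcal{M}$ of \cite{You} is the space of finitely supported complex functions on their isometry classes, with action
\[
([U]\star\varphi)(E)=\sum_{U'\subset E\text{ isotropic},\ U'\simeq U}\varphi(U'^{\perp}/U').
\]
We identify the Hall algebra with $\Lambda$ by sending a module of type $\mu$ to $q^{-n(\mu)}P_\mu(z;q^{-1})$, as in \cite[III.3]{Mac}. Partitions are written in increasing order and padded with zeros on the left. Thus $n(\mu)=\sum_i(n-i)\mu_i$.

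A quadratic module of type $\lambda$ is classified by one sign for each distinct non-zero part of $\lambda$, namely the value of $\eta$ on the discriminant of the corresponding Jordan block. Given $\chi\in\{0,1\}^n$, constant on equal parts and zero on the zero parts, let $\varphi_{\lambda,\chi}\in\mathcal{M}$ be supported on modules of type $\lambda$, with value
\[
\omega^{\lfloor|\chi|/2\rfloor}\,v^{-n(\lambda)}\prod_P\eta(\det Q_P)^{\chi_P}.
\]
These functions are a basis of $\mathcal{M}$.

When $\cO=\Fq[[\varpi]]$, a quadratic module of length $m$ is an $m$-dimensional quadratic space over $\Fq$ with a nilpotent self-adjoint operator. The function $\varphi_{\lambda,\chi}$ is then the Frobenius trace of a local system on an orbit of such operators. Let $\Phi_{\lambda,\chi}$ be the trace of its intersection complex. We will see that $\Phi_{\lambda,\chi}$ is a combination of the $\varphi_{\nu,\psi}$ whose coefficients are universal polynomials in $v$. We use these polynomials to define $\Phi_{\lambda,\chi}$ for every $\cO$.

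The Fock space $\cF$ has a basis indexed by partitions. Its part of degree $m$ is identified, for any $n\geq m$, with the span of the $\ket{\alpha+\rho}\in\cF_n$ with $\alpha$ a partition of $m$. The action of symmetric functions and the vectors $G(\alpha)$ do not depend on $n$ \cite{KMS}, \cite{LT}. We specialize $\cF$ at $v=q^{-1/2}$.

\begin{Thm}
\label{thm:hall}
There is an isomorphism of $\Lambda$-modules
\[
\mathcal{M}\xrightarrow{\ \sim\ }\cF\otimes_\Lambda\cF
\]
which sends $\varphi_{\lambda,\chi}$ to $\cS(f_{\lambda,\chi})$ and $\Phi_{\lambda,\chi}$ to $S_\mu G(\alpha)\otimes G(\beta)$. Here $\cS$ and the labels \eqref{eq:label} are computed with any even $n>|\lambda|$.
\end{Thm}
\begin{proof}
An integral lattice $L$ has the discriminant form $L^\vee/L$. Pull back functions along this map and extend them by zero to non-integral lattices. Integral overlattices $L'\supset L$ correspond to isotropic submodules $U'\subset L^\vee/L$, and $L'^\vee/L'=U'^\perp/U'$. Hence pull-back intertwines a module of type $\mu$ with the Hecke operator of type $\mu$. The Satake transform of this operator is $v^{-(n-1)|\mu|}q^{-n(\mu)}P_\mu(z;q^{-1})$ \cite[V.3]{Mac}.

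A direct computation gives $d(\lambda)=\lfloor(n-1)|\lambda|/2\rfloor-n(\lambda)$. Rescale the pull-back by $v^{\lfloor(n-1)m/2\rfloor}$ on modules of length $m$. It then becomes $\Lambda$-linear, and it sends $\varphi_{\lambda,\chi}$ to $f_{\lambda,\chi}$ whenever $n>|\lambda|$.

We claim that it sends $\Phi_{\lambda,\chi}$ to $\IC_{\lambda,\chi}$. Let $\cO=\Fq[[\varpi]]$, and let $Q$ be the Gram matrix of an $m$-dimensional quadratic space over $\Fq$. Consider the map
\[
(g,T)\mapsto g\,Q(\varpi-T)\,g^T,\qquad g\in GL_m(\cO),\quad T\text{ self-adjoint for }Q .
\]
Division with remainder by $\varpi-T$ shows that its differential is surjective modulo each power of $\varpi$. The determinant has valuation $m$ exactly when $T$ is nilpotent, and the discriminant form is then the quadratic module defined by $(Q,T)$. Splitting off a unimodular summand of rank one, by taking a Schur complement, is also a smooth operation. The claim follows, because intersection complexes are compatible with smooth pull-back.

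For even $n>m$, equation \eqref{eq:label} matches the pairs $(\lambda,\chi)$ with $|\lambda|=m$ bijectively with the triples of partitions $(\alpha,\beta,\mu)$ such that $\alpha,\beta$ are restricted and $|\alpha|+|\beta|+2|\mu|=m$. This matching does not depend on $n$. The corresponding vectors $S_\mu G(\alpha)\otimes G(\beta)$ are a basis of the part of $\cF\otimes_\Lambda\cF$ of degree $m$, and they do not depend on $n$ either. The result now follows from Theorem \ref{thm:main}.
\end{proof}

The action of quantum affine $\mathfrak{sl}_2$ on $\cF$ commutes with $\Lambda$, and $\cF\simeq V\otimes\Lambda$, where $V$ is the basic representation \cite{KMS}. Theorem \ref{thm:hall} therefore gives $\mathcal{M}$ two commuting actions of this quantum group, both commuting with the Hall algebra, and a decomposition
\[
\mathcal{M}\simeq V\otimes V\otimes\Lambda .
\]

\begin{Ex}
In length two, $\varphi_{(1,1),0}$ and $\varphi_{(1,1),1}$ correspond to $\ket\emptyset\otimes\ket{1,1}$ and $\ket{1,1}\otimes\ket\emptyset$, where we now label basis vectors of $\cF$ by partitions. The function $\varphi_{(2),1}=\Phi_{(2),1}$ corresponds to $\ket1\otimes\ket1$. The remaining intersection complex is
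\[
\Phi_{(2),0}=S_{(1)}\star\varphi_\emptyset=\varphi_{(2),0}+v\,(\varphi_{(1,1),0}+\varphi_{(1,1),1}).
\]
It corresponds to $(\ket2+v\ket{1,1})\otimes\ket\emptyset=\ket\emptyset\otimes(\ket2+v\ket{1,1})$.
\end{Ex}

\footnotesize

\begin{thebibliography}{99}

\bibitem{BBD} A. Beilinson, J. Bernstein and P. Deligne, Faisceaux pervers, \emph{Ast\'erisque} 100 (1982).

\bibitem{BBBG} B. Brubaker, V. Buciumas, D. Bump and H. Gustafsson, Vertex operators, solvable lattice models and metaplectic Whittaker functions, \emph{Comm. Math. Phys.} 380 (2020).

\bibitem{CVX} T.-H. Chen, K. Vilonen and T. Xue, Springer correspondence for the split symmetric pair in type $A$, \emph{Compos. Math.} 154 (2018).

\bibitem{CY} T.-H. Chen and L. Yi, Singularities of orbit closures in loop spaces of symmetric varieties, preprint (2023).

\bibitem{CO} G. Chinta and O. Offen, A metaplectic Casselman--Shalika formula for $GL_r$, \emph{Amer. J. Math.} 135 (2013).

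\bibitem{CZ} M. Corato-Zanarella, Spherical functions of symmetric forms and a conjecture of Hironaka, preprint (2023).

\bibitem{Eno} N. Enomoto, A quiver construction of symmetric crystals, \emph{Int. Math. Res. Not.} (2009), arXiv:0806.3615.

\bibitem{Hir88} Y. Hironaka, Spherical functions of hermitian and symmetric forms I, \emph{Japan. J. Math.} 14 (1988).

\bibitem{Hir99} Y. Hironaka, Spherical functions and local densities on hermitian forms, \emph{J. Math. Soc. Japan} 51 (1999).

\bibitem{HS} Y. Hironaka and F. Sato, Spherical functions and local densities of alternating forms, \emph{Amer. J. Math.} 110 (1988).

\bibitem{Jac} H. Jacquet, Repr\'esentations distingu\'ees pour le groupe orthogonal, \emph{C. R. Acad. Sci. Paris} 312 (1991).

\bibitem{KMS} M. Kashiwara, T. Miwa and E. Stern, Decomposition of $q$-deformed Fock spaces, \emph{Selecta Math.} 1 (1995).

\bibitem{LT} B. Leclerc and J.-Y. Thibon, Littlewood--Richardson coefficients and Kazhdan--Lusztig polynomials, \emph{Adv. Stud. Pure Math.} 28 (2000).

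\bibitem{vL} M. van Leeuwen, An application of Hopf-algebra techniques to representations of finite classical groups, \emph{J. Algebra} 140 (1991).

\bibitem{Lus81} G. Lusztig, Green polynomials and singularities of unipotent classes, \emph{Adv. Math.} 42 (1981).

\bibitem{Lus89} G. Lusztig, Affine Hecke algebras and their graded version, \emph{J. Amer. Math. Soc.} 2 (1989).

\bibitem{LV} G. Lusztig and D. Vogan, Singularities of closures of $K$-orbits on flag manifolds, \emph{Invent. Math.} 71 (1983).

\bibitem{Mac} I. G. Macdonald, \emph{Symmetric functions and Hall polynomials}, 2nd ed., Oxford University Press, 1995.

\bibitem{Sak} Y. Sakellaridis, Spherical functions on spherical varieties, \emph{Amer. J. Math.} 135 (2013).

\bibitem{SH} F. Sato and Y. Hironaka, Local densities of representations of quadratic forms over $p$-adic fields (the non-dyadic case), \emph{J. Number Theory} 83 (2000).

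\bibitem{VV} M. Varagnolo and E. Vasserot, Canonical bases and affine Hecke algebras of type B, \emph{Invent. Math.} 183 (2011), arXiv:0911.5209.

\bibitem{You} M. B. Young, The Hall module of an exact category with duality, \emph{J. Algebra} 446 (2016), arXiv:1212.0531.

\end{thebibliography}

\end{document}
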